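\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\runin}[1]{\smallskip\noindent\textit{\textbf{#1}}}

\title{Lower Bounds for Saddle Connections of Flat Cone Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Masur proved that a rational polygon has at least $cR^2$ generalized diagonals of length at most $R$. His proof uses Teichm\"uller dynamics. For a polygon with arbitrary angles, the known lower bounds have growth exponent one.

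We prove that the exponent is at least two for every polygon and every flat cone surface. There are at least $cR^2/(\log R)^2$ saddle connections of length at most $R$ for all large $R$, and at least $cR^2$ for a set of $R$ of positive lower logarithmic density. The constants are explicit and depend only on the area and the total cone angle. The proof combines a Siegel--Veech formula on the frame bundle with a capacity estimate for long rectangles that contain no singularity.

For every simply connected polygon, we also show that the billiard complexity is at least $cn^3/(\log n)^2$, and that the $n$-cell of almost every point has measure $n^{-3+o(1)}$ and diameter $n^{-1+o(1)}$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Flat Cone Surfaces and Polygons}
A \textbf{flat cone surface} $X$ is a closed connected oriented surface with a metric that is flat outside a finite nonempty set $\Sigma$ of cone points. The cone angles are arbitrary positive numbers, and the value $2\pi$ is allowed. We write $A$ for the area of $X$ and $\Theta$ for the sum of its cone angles.

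A \textbf{saddle connection} is an oriented geodesic segment that meets $\Sigma$ exactly at its two ends. We denote its length by $|\gamma|$, and we denote by $N(X,R)$ the number of saddle connections with $|\gamma|\le R$.

Let $P$ be a polygon in the plane. A \textbf{generalized diagonal} is a billiard trajectory from a vertex to a vertex. Let $N(P,R)$ be the number of those of length at most $R$, with the sides of $P$ included. Two copies of $P$ glued along the boundary form a flat cone surface $X_P$. Its saddle connections project to generalized diagonals, and this projection is at most four-to-one. Hence
\begin{equation}\label{equ:double}
N(P,R)\ge \tfrac14\,N(X_P,R).
\end{equation}

The phase space $\mathcal B$ of the billiard map consists of the pairs $\zeta=(s,\varphi)$, where $s\in\partial P$ is not a vertex and $\varphi\in(-\pi/2,\pi/2)$ is the angle with the inward normal. It carries the invariant measure $d\nu=\cos\varphi\,ds\,d\varphi$. The \textbf{$n$-cell} $C_n(\zeta)$ is the set of points whose first $n$ collisions, the starting point included, exist and lie on the same sides as those of $\zeta$. The \textbf{complexity} $p(n)$ is the number of $n$-cells.

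\subsection{Counting Saddle Connections}
Estimating the number of generalized diagonals from above and from below is part of the third of Katok's five resistant problems~\cite{Kat04}; see also~\cite{Sch22,KNT}. This paper concerns the estimate from below.

\runin{Rational polygons and translation surfaces.}
When all angles of $P$ are rational multiples of $\pi$, Masur~\cite{Mas88,Mas90} proved that $N(P,R)$ lies between two positive multiples of $R^2$. Cassaigne, Hubert and Troubetzkoy~\cite{CHT} deduced that $p(n)$ has order $n^3$ for rational convex polygons. On translation surfaces, quadratic lower bounds also hold in each sector of directions, with a constant depending on the surface~\cite{MTW} or on its stratum~\cite{Doz}.

\runin{Irrational polygons.}
For arbitrary angles, Katok~\cite{Kat87} proved that the growth is subexponential, and Scheglov~\cite{Sch12} made this explicit for almost every triangle. The lower bounds known to us are the following.
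\begin{itemize}
\item Troubetzkoy~\cite{Tro} proved $p(n)\ge cn^2$ for every polygon. This corresponds to linear growth of $N(P,R)$.
\item For each $k$, Hooper~\cite{Hoo} constructed irrational polygons with $N(P,R)\ge cR(\log R)^k$.
\item Scheglov~\cite{Sch22} proved that almost every right triangle has $N(P,R)\ge R^{2/\sqrt3-\varepsilon}$ along a sequence $R\to\infty$.
\item Krueger, Nogueira and Troubetzkoy~\cite{KNT} obtained $N(P,R)=R^{2+o(1)}$ and $p(n)=n^{3+o(1)}$ along a subsequence, for a dense $G_\delta$ set of polygons built by rational approximation.
\end{itemize}
As for individual cells, Galperin, Kr\"uger and Troubetzkoy~\cite{GKT} showed that $C_n(\zeta)$ shrinks to $\zeta$ whenever $\zeta$ is not periodic, without a rate. It is proved in~\cite{KNT} that $C_n(\zeta)$ almost surely contains a ball of radius $n^{-3-o(1)}$.

\subsection{Main Results}
Let $S$ be the space of directions at the cone points of $X$. It is a disjoint union of circles of total length $\Theta$. For $I\subseteq S$, let $N_I(R)$ be the number of saddle connections of length at most $R$ whose initial direction lies in $I$. Thus $N_S(R)=N(X,R)$.

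\begin{theorem}\label{thm:main}
Let $X$ be a flat cone surface, and let $I\subseteq S$ be a finite union of arcs of total length $|I|>0$.
\begin{enumerate}
\item \textbf{All Lengths:} For every sufficiently large $R$,
$$
N(X,R)\ \ge\ 10^{-9}\,\frac{\Theta^2}{A}\,\frac{R^2}{(\log R)^2}.
$$

\item \textbf{Logarithmic Average:}
$$
\limsup_{R\to\infty}\frac{N_I(R)}{R^2}\ \ge\ \liminf_{R\to\infty}\frac1{\log R}\int_1^R\frac{N_I(r)}{r^2}\,\frac{dr}{r}\ \ge\ \frac{|I|^2}{32\pi A}.
$$

\item \textbf{Quadratic Scales:} For every $\varepsilon\in(0,1)$, the set of $t\ge0$ such that
$$
N_I(e^t)\ \ge\ \varepsilon\,\frac{|I|^2}{32\pi A}\,e^{2t}
$$
has lower density at least $(1-\varepsilon)/2$.

\item \textbf{Logarithm Law:} For a unit tangent vector $z$, let $d_T(z)$ be the distance from $\Sigma$ to the geodesic segment of length $T$ issued from $z$. For every $\varepsilon>0$, almost every $z$ satisfies, for all large $T$,
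$$
\frac{1}{T(\log T)^{1+\varepsilon}}\ \le\ d_T(z)\ \le\ \frac{(\log T)^{2+\varepsilon}}{T}.
$$
\end{enumerate}
\end{theorem}

For billiards we obtain the following statements. No assumption is made on the angles.

\begin{theorem}\label{thm:polygon}
For every polygon $P$ there is a constant $c>0$ with the following properties.
\begin{enumerate}
\item \textbf{Generalized Diagonals:} We have $N(P,R)\ge cR^2/(\log R)^2$ for all large $R$, and $N(P,R)\ge cR^2$ for a set of $R$ of positive lower logarithmic density.

\item \textbf{Complexity:} If $P$ is simply connected, then $p(n)\ge cn^3/(\log n)^2$ for all $n\ge2$. If $P$ is convex, then moreover $\limsup_n p(n)/n^3>0$.

\item \textbf{Size of Cells:} If $P$ is simply connected and $\varepsilon>0$, then $\nu$-almost every $\zeta$ satisfies, for all large $n$,
$$
\frac{(\log n)^{-2-\varepsilon}}{n^3}\le\nu\big(C_n(\zeta)\big)\le\frac{(\log n)^{4+\varepsilon}}{n^3},
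\qquad
\frac{(\log n)^{-1-\varepsilon}}{n}\le\diam C_n(\zeta)\le\frac{(\log n)^{2+\varepsilon}}{n}.
$$
\end{enumerate}
\end{theorem}

Rational polygons show that the exponents cannot be increased. The lower-bound problem is therefore solved at the level of exponents. The least possible value of $\liminf\log N(P,R)/\log R$ is $2$, and for simply connected polygons the least possible value of $\liminf\log p(n)/\log n$ is $3$.

\begin{remark}
We do not prove that $N(X,R)\ge cR^2$ for \emph{all} large $R$. We do not know whether the factor $(\log R)^2$ in Theorem~\ref{thm:main}(1) can be removed.
\end{remark}

\begin{remark}
The dependence on $\Theta^2/A$ is the correct one. Consider a translation surface tiled by $k$ unit squares, with every vertex in $\Sigma$. Then $\Theta=2\pi k$, $A=k$ and $N(X,R)\sim(6k/\pi)R^2$. The constant in Theorem~\ref{thm:main}(2) for $I=S$ equals $\pi k/8$, which is within a factor $5$ of the true value for every $k$.
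\end{remark}

\subsection{Comparison with Siegel--Veech Measures}
Veech~\cite{Vee} computed averages of counting functions of translation surfaces from the action of $SL(2,\R)$. Fu~\cite{Fu} showed that Siegel--Veech transforms can be studied for irrational cone angles, where that action is missing. His method is to unfold each geodesic and to integrate over the region of parameters on which it exists. These regions are organized by Delaunay triangulations, that is, by maximal immersed disks containing no singularity. Fu uses this to describe the regularity of the averaged length distribution and its behavior near zero.

We study a different question, the growth at infinity on one fixed surface. We integrate over the frame bundle of $X$. A frame assigns a vector of $\R^2$ to each geodesic segment issued from its base point, so the transforms apply to functions on the plane. They satisfy an exact Siegel--Veech formula (Proposition~\ref{prop:SV}). For functions of the length alone, this formula is the average over endpoints found by Boshernitzan and published by Gutkin and Rams~\cite{GR}. We use maximal immersed rectangles of a fixed, very thin shape, which resemble Delaunay disks.

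\begin{remark}
Theorem~\ref{thm:main} also gives information on the measures $\mu^{sc}_{\underline k}$ of~\cite{Fu} at infinity. A flat cone sphere with $n$ singularities has $\Theta=2\pi(n-2)$. By Fatou's lemma, there is an absolute constant $c>0$ such that, in the notation of~\cite{Fu},
$$
\liminf_{R\to\infty}\frac{(\log R)^2}{R^2}\,\mu^{sc}_{\underline k}(0,R)\ \ge\ c\,(n-2)^2\,\mu_{Thu}\big(\mathbb P\Omega(\underline k)\big).
$$
\end{remark}

\subsection{Proof Strategy}
A packing argument in the frame bundle, in the spirit of Minkowski's theorem, shows that $\sum_{|\gamma|\le R}1/|\gamma|$ grows at least linearly (Proposition~\ref{prop:packing}). This gives parts (2) and (3) of Theorem~\ref{thm:main}. For translation surfaces, an averaged bound of this kind is turned into a bound for each $R$ by means of the quadratic upper bound; see~\cite[Section~3]{Doz}, which follows Masur. No such upper bound is available here, and the sum might be dominated by short saddle connections.

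To treat each length separately, we prove a dichotomy (Proposition~\ref{prop:dichotomy}). Either there are many saddle connections, or a definite proportion of the frames are centers of immersed rectangles of large area. Theorem~\ref{thm:rectangles} excludes the second alternative. It states that the centers of immersed $2T\times2w$ rectangles have measure $O\big(\log(1/w)/(Tw)\big)$.

The proof of Theorem~\ref{thm:rectangles} uses an energy inequality for angular Fourier modes (Lemma~\ref{lem:energy}), which is not new. Up to the constant, it is proved for doubled triangles in~\cite[Section~4]{OAI}. It rests on the Cauchy--Riemann identities of Forni~\cite{For} and Forni--Moll~\cite{FM}. In~\cite{OAI} it is applied to neighborhoods of segments with $Tw$ small, which fill most of the phase space, in order to prove ergodicity. We work in the opposite regime, where $Tw$ is large. We apply the inequality to a cutoff of the size of the maximal rectangle. The angular average of this function vanishes near $\Sigma$, so the capacity of a neighborhood of $\Sigma$ bounds its energy from below. An iteration then gives the theorem. The logarithm in Theorem~\ref{thm:main}(1) comes from this capacity.

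\subsection{Organization}
Section~\ref{sec:background} introduces frames and immersed rectangles.

Section~\ref{sec:SV} proves the Siegel--Veech formula, the packing bound and the dichotomy.

Section~\ref{sec:rectangles} estimates the measure of the centers of long rectangles.

Sections~\ref{sec:proofmain} and~\ref{sec:proofpolygon} prove Theorems~\ref{thm:main} and~\ref{thm:polygon}.

\section{Notation and Background}\label{sec:background}

\noindent\textit{\textbf{Convention.}} We fix a flat cone surface $X$, put $X^*=X\setminus\Sigma$, and identify $\R^2$ with $\mathbb C$. There are finitely many saddle connections of bounded length. We write $\ell_0>0$ for the length of the shortest one.

\subsection{Frames}
Let $M$ be the unit tangent bundle of $X^*$. We call $z\in M$ a \textbf{frame}, since it determines an oriented isometry from $\R^2$ to the tangent plane that sends $(1,0)$ to $z$. The Liouville probability measure on $M$ is
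$$
d\mu=\frac{dA\,d\theta}{2\pi A}.
$$

For $z\in M$, let $U_z\subseteq\R^2$ be the set of vectors $v$ such that the geodesic with initial velocity $v$ stays in $X^*$ during the time interval $[0,1]$. It is open and star-shaped. Since the metric is flat, the exponential map $\exp_z:U_z\to X^*$ is a local isometry. For $v\in U_z$, put
$$
\tau_vz:=(d\exp_z)_v(1,0)\in M.
$$
This is the parallel transport of $z$ along the geodesic. The geodesic flow is $g_t=\tau_{(t,0)}$. The map $\tau_v$ is conjugate to $g_{|v|}$ by a rotation of the fibers. So it is defined almost everywhere, preserves $\mu$, and has inverse $\tau_{-v}$.

The same construction applies at a cone point. For $\sigma\in S$, let $U_\sigma$ be the set of vectors $u=re^{i\alpha}$, with $r>0$ and $|\alpha|<\pi$, such that the geodesic of length $r$ with initial direction $\sigma+\alpha$ meets $\Sigma$ only at time zero. This set is open, and the endpoint defines a local isometry $\exp_\sigma:U_\sigma\to X^*$. We put $\tau_u\sigma:=(d\exp_\sigma)_u(1,0)\in M$.

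\subsection{Immersed Rectangles}
An \textbf{immersion} of an open set $K\subseteq\R^2$ is an orientation-preserving local isometry $\iota:K\to X^*$. It need not be injective. We write $\hat\iota(u):=d\iota_u(1,0)\in M$.

\begin{lemma}\label{lem:immersion}
Let $K\subseteq\R^2$ be open and convex.
\begin{enumerate}
\item Let $\iota$ be an immersion of $K$, let $u\in K$ and let $z=\hat\iota(u)$. Then $K-u\subseteq U_z$, and $\tau_vz=\hat\iota(u+v)$ for $v\in K-u$.
\item Let $\iota$ be an immersion of $K$. Suppose that $0\in\partial K$, that $K$ misses the negative real axis, and that $\iota(tu)$ tends to a cone point as $t\to0^+$ for some $u\in K$. Then there is $\sigma\in S$ such that $K\subseteq U_\sigma$ and $\hat\iota(u')=\tau_{u'}\sigma$ for all $u'\in K$.
\item Suppose that $K$ is a product of two intervals and that $\tau_{(0,y)}g_xz$ is defined for all $(x,y)\in K$. Then there is an immersion $\iota$ of $K$ with $\hat\iota(x,y)=\tau_{(0,y)}g_xz$.
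\end{enumerate}
\end{lemma}

\begin{proof}
An immersion sends segments to geodesics and constant vector fields to parallel ones. This proves (1).

In (2), the map $\iota$ is $1$-Lipschitz, so it extends continuously to $0$, and its value there is a cone point $q$. For $u'\in K$, the segment $(0,u']$ lies in $K$ and is sent to a geodesic issued from $q$. Small circular arcs in $K$ centered at $0$ are therefore sent, preserving length and orientation, to arcs of the same radius centered at $q$. So the initial direction of that geodesic is $\sigma+\arg u'$, with $\sigma$ independent of $u'$. Hence $\iota=\exp_\sigma$ on $K$.

In (3), let $\iota(x,y)$ be the base point of $\tau_{(0,y)}g_xz$. Along each geodesic $x=\mathrm{const}$, the Jacobi field $\partial_x\iota$ starts with the value $g_xz$ and with zero derivative. As the metric is flat, this field is parallel. Thus $(\partial_x\iota,\partial_y\iota)$ is the orthonormal frame $\tau_{(0,y)}g_xz$.
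\end{proof}

\begin{definition}
For $T,w>0$, put
$$
Q(T,w):=(-T,T)\times(-w,w),\qquad E(T,w):=\{z\in M\mid Q(T,w)\subseteq U_z\}.
$$
We say that a frame in $E(T,w)$ is the center of an \textbf{empty rectangle}.
\end{definition}

By Lemma~\ref{lem:immersion}(1), we have $z\in E(T,w)$ if and only if $z=\hat\iota(0)$ for some immersion $\iota$ of $Q(T,w)$.

\section{Siegel--Veech Transforms on the Frame Bundle}\label{sec:SV}

\subsection{The Siegel--Veech Formula}
Let $\Omega:=\{(\sigma,u)\in S\times\R^2\mid u\in U_\sigma\}$, and define $\tau:\Omega\to M$ by $\tau(\sigma,u)=\tau_u\sigma$. A point of $\tau^{-1}(z)$ is a geodesic segment from $\Sigma$ to the base point of $z$, and $u$ is its vector read in the frame $z$. We give $S\times\R^2$ the measure $d\sigma\,du$ and write $|B|$ for the measure of a subset $B$.

\begin{definition}
The \textbf{Siegel--Veech transform} of a Borel function $F:S\times\R^2\to[0,\infty]$ is the function on $M$ given by
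$$
\hat F(z):=\sum_{(\sigma,u)\in\tau^{-1}(z)}F(\sigma,u).
$$
\end{definition}

\begin{proposition}\label{prop:SV}
For every such $F$,
$$
\int_M\hat F\,d\mu=\frac1{2\pi A}\int_S\int_{\R^2}F(\sigma,u)\,du\,d\sigma.
$$
In particular, $\mu(\tau(B\cap\Omega))\le|B|/(2\pi A)$ for every Borel set $B$. If $\tau$ is injective on $B\cap\Omega$, then $|B|\le2\pi A$.
\end{proposition}

\begin{proof}
Write $u=re^{i\alpha}$ and $\sigma'=\sigma+\alpha$, so that $d\sigma\,du=r\,dr\,d\sigma'\,d\alpha$. Only countably many $\sigma'$ are directions of saddle connections, so the open set $\Omega$ has full measure. The base point of $\tau(\sigma,u)$ has local polar coordinates $(r,\sigma')$, in which $dA=r\,dr\,d\sigma'$. The frame makes the angle $-\alpha$ with the radial direction. Hence $\tau$ is a local diffeomorphism that pulls $dA\,d\theta$ back to $d\sigma\,du$. The identity is the change of variables formula, counted with multiplicity. The last two assertions follow by taking for $F$ the indicator function of $B$.
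\end{proof}

\begin{corollary}\label{cor:nonempty}
For all $T,w>0$, we have $\mu\big(M\setminus E(T,w)\big)\le 2\Theta Tw/(\pi A)$.
\end{corollary}

\begin{proof}
If $z\notin E(T,w)$, then a geodesic segment with some vector $v\in Q(T,w)$ joins the base point of $z$ to $\Sigma$. For almost every $z$, this vector is not real. Reversing the segment gives $z=\tau_{-v}\sigma$ for some $\sigma$. Apply Proposition~\ref{prop:SV} to $B=S\times Q(T,w)$.
\end{proof}

\subsection{A Packing Bound}
For $I\subseteq S$, let $G_I(R)$ be the sum of $1/|\gamma|$ over the saddle connections counted by $N_I(R)$.

\begin{proposition}\label{prop:packing}
If $I$ is a finite union of arcs with $|I|>0$, then
$$
\liminf_{R\to\infty}\frac{G_I(R)}{R}\ge\frac{|I|^2}{16\pi A}.
$$
\end{proposition}

\begin{proof}
Put $w=4\pi A/(|I|R)$, with $R$ so large that $w<\ell_0$. Let $K=\big([0,R]\times[-w,w]\big)\setminus\{0\}$, and let $J$ be the set of $\sigma\in S$ such that $K\subseteq U_\sigma$.

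We claim that $\tau$ is injective on $J\times(0,R)\times(0,w)$. Suppose that $\tau_u\sigma=\tau_{u'}\sigma'=z$, where the abscissa of $u$ is at least that of $u'$. If $u=u'$, then following the geodesic with vector $-u$ from $z$ gives $\sigma=\sigma'$. If $u\neq u'$, then the segment from $u$ to $u-u'$ lies in $K$. Its image under $\exp_\sigma$ is the geodesic with vector $-u'$ issued from $z$, so this geodesic stays in $X^*$. On the other hand it ends in $\Sigma$, because $z=\tau_{u'}\sigma'$. This contradiction proves the claim. Proposition~\ref{prop:SV} now gives $|J|Rw\le2\pi A$, that is, $|J|\le|I|/2$.

Let $\sigma\in I\setminus J$. There is a saddle connection $\gamma$ with initial direction $\sigma+\alpha$, where $|\alpha|\le\pi/2$ and $|\gamma|e^{i\alpha}\in K$. Thus $|\gamma|\le R+w$ and
$$
|\alpha|\le\arcsin\frac w{|\gamma|}=(1+o(1))\frac w{|\gamma|}\qquad(R\to\infty).
$$
The error is uniform because $|\gamma|\ge\ell_0$. Moreover $\sigma+\alpha\in I$, unless $\sigma$ is within $\arcsin(w/\ell_0)$ of an endpoint of $I$. It follows that
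$$
\frac{|I|}2\le|I\setminus J|\le o(1)+(2+o(1))\,w\,G_I(R+w).
$$
Substituting the value of $w$ completes the proof.
\end{proof}

\subsection{Saddle Connections and Empty Rectangles}

\begin{proposition}\label{prop:dichotomy}
For $0<w\le T$,
$$
1-2\mu\big(E(T,w)\big)\le\frac{16\,w^2}{\pi A}\,N(X,9T).
$$
\end{proposition}

\begin{proof}
Write $E=E(T,w)$. Let $J\subseteq S$ be the set of directions within distance $w/T$ of the initial direction of a saddle connection of length at most $9T$. Then $|J|\le2(w/T)N(X,9T)$. For $\sigma\notin J$, the set $U_\sigma$ contains the sector $\{re^{i\alpha}\mid0<r<9T,\ |\alpha|<w/T\}$. Since $w\le T$, this gives
\begin{equation}\label{equ:sector}
(2T,8T)\times(-2w,2w)\subseteq U_\sigma\qquad\text{for }\sigma\notin J.
\end{equation}

Let $Z$ be the set of frames $z$ such that $g_tz$ is defined for all $t\in\R$ and neither $g_{3T}z$ nor $g_{-3T}z$ lies in $E$. Then $\mu(Z)\ge1-2\mu(E)$, and $Z$ is invariant under $z\mapsto-z$. Put $B=J\times[0,4T]\times[-w,w]$. We show that for each $z\in Z$, one of $z$ and $-z$ lies in $\tau(B\cap\Omega)$.

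Let $h$ be the largest number such that $Q(4T,h)\subseteq U_z$. It is positive, because $U_z$ is open and contains the real axis. It is less than $w$, because otherwise $g_{3T}z\in E$ by Lemma~\ref{lem:immersion}(1). By maximality and compactness, the boundary of $Q(4T,h)$ contains a point $v=(x,y)\notin U_z$. Since $U_{-z}=-U_z$, we may replace $z$ by $-z$ and assume that $x\le0$. Put $u=-v\in[0,4T]\times[-w,w]$.

The rectangle $K=Q(4T,h)+u$ contains $u$ and has $0$ on its boundary. It lies in the open upper or lower half-plane if $|y|=h$. Otherwise $x=-4T$, and it lies in the open right half-plane. The formula $\iota(u')=\exp_z(u'-u)$ defines an immersion of $K$. As $t\to0^+$, the point $\iota(tu)=\exp_z((1-t)v)$ tends to a cone point, because $v\notin U_z$. By Lemma~\ref{lem:immersion}(2), there is $\sigma\in S$ with
$$
z=\tau_u\sigma\qquad\text{and}\qquad g_{3T}z=\tau_{u+(3T,0)}\sigma.
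$$
The rectangle $u+(3T,0)+Q(T,w)$ is contained in $(2T,8T)\times(-2w,2w)$. If $\sigma\notin J$, then $\exp_\sigma$ immerses it by~\eqref{equ:sector}, and so $g_{3T}z\in E$. This is excluded. Hence $\sigma\in J$ and $(\sigma,u)\in B\cap\Omega$.

By Proposition~\ref{prop:SV},
$$
\mu(Z)\le2\cdot\frac{|J|\cdot8Tw}{2\pi A}\le\frac{16\,w^2}{\pi A}\,N(X,9T).
$$
\end{proof}

\section{The Measure of Long Empty Rectangles}\label{sec:rectangles}

This section is devoted to the following estimate.

\begin{theorem}\label{thm:rectangles}
There is $w_0=w_0(X)\in(0,1/2)$ such that, whenever $0<w\le\min(w_0,T)$,
$$
\mu\big(E(T,w)\big)\le256\,\frac A\Theta\cdot\frac{\log(1/w)}{Tw}.
$$
\end{theorem}

\subsection{The Energy Inequality}
In a flat chart with coordinates $(x,y,\theta)$ on $M$, put
$$
\partial_\parallel=\cos\theta\,\partial_x+\sin\theta\,\partial_y,\qquad
\partial_\perp=-\sin\theta\,\partial_x+\cos\theta\,\partial_y.
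$$
These vector fields generate $\tau_{(t,0)}$ and $\tau_{(0,t)}$. For a function $f$ on $M$, let $f_0$ be the function on $X^*$ obtained by averaging $f$ over the fibers. We write $\|\cdot\|$ for the norm of $L^2(\mu)$.

The next lemma is a variant of the coefficient estimate in~\cite[Section~4]{OAI}; see also~\cite[Lemma~3.3 and Corollary~4.2]{FM}. We include the proof because we need it on an arbitrary flat cone surface.

\begin{lemma}\label{lem:energy}
Let $f:M\to\R$ be locally Lipschitz with compact support. Then
$$
\int_X|\nabla f_0|^2\,dA\le2A\,\|\partial_\parallel f\|\,\|\partial_\perp f\|.
$$
\end{lemma}

\begin{proof}
Both sides are continuous for the Sobolev norm $W^{1,2}(M)$, so we may assume that $f$ is smooth. In a flat chart, write $f=\sum_kf_ke^{ik\theta}$, $\partial=\frac12(\partial_x-i\partial_y)$ and $\bar\partial=\frac12(\partial_x+i\partial_y)$.

A change of chart multiplies $f_k$ by a constant of modulus one. So the functions $|\partial f_k|$ and $|\bar\partial f_k|$ and the $1$-form $f_k\,d\overline{f_k}$ are globally defined, with compact support in $X^*$. We have
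$$
\tfrac i2\,d\big(f_k\,d\overline{f_k}\big)=\big(|\partial f_k|^2-|\bar\partial f_k|^2\big)\,dA.
$$
By Stokes' theorem,
$$
a_k:=\int_X|\partial f_k|^2\,dA=\int_X|\bar\partial f_k|^2\,dA.
$$

Since $\partial_\parallel=e^{i\theta}\partial+e^{-i\theta}\bar\partial$ and $\partial_\perp=ie^{i\theta}\partial-ie^{-i\theta}\bar\partial$, the Fourier coefficients of the two derivatives are
$$
(\partial_\parallel f)_k=\partial f_{k-1}+\bar\partial f_{k+1},\qquad
(\partial_\perp f)_k=i\big(\partial f_{k-1}-\bar\partial f_{k+1}\big).
$$
The inequality $|\alpha|^2-|\beta|^2\le|\alpha+\beta|\,|\alpha-\beta|$ gives
$$
a_{k-1}-a_{k+1}\le\int_X|(\partial_\parallel f)_k|\,|(\partial_\perp f)_k|\,dA.
$$
We sum this over odd $k\ge1$. The left side telescopes to $a_0$, because $a_k\to0$. For a real function $\phi$ on $M$, Parseval's identity gives $\sum_{k\ge1}\int_X|\phi_k|^2\,dA\le\frac A2\|\phi\|^2$. By the Cauchy--Schwarz inequality, $a_0\le\frac A2\|\partial_\parallel f\|\,\|\partial_\perp f\|$. Finally, $|\nabla f_0|^2=4|\partial f_0|^2$ because $f_0$ is real.
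\end{proof}

\subsection{Capacity of the Cone Points}

\begin{lemma}\label{lem:capacity}
There is $w_0\in(0,1/2)$ with the following property. If $0<w\le w_0$ and $\phi:X\to\R$ is a Lipschitz function that vanishes within distance $w/2$ of $\Sigma$, then
$$
\Big(\frac1A\int_X\phi\,dA\Big)^2\le\frac{2\log(1/w)}\Theta\int_X|\nabla\phi|^2\,dA.
$$
\end{lemma}

\begin{proof}
Put $\mathcal E=\int_X|\nabla\phi|^2\,dA$. Choose $r_0>0$ such that the $r_0$-neighborhood $V$ of $\Sigma$ is a disjoint union of round cones, with polar coordinates $(r,\sigma)\in[0,r_0)\times S$. Assume that $w<r_0$. For $r<r_0$, the Cauchy--Schwarz inequality gives
$$
\Big|\frac1\Theta\int_S\phi(r,\sigma)\,d\sigma\Big|
\le\frac1\Theta\int_S\int_{w/2}^{r_0}|\partial_r\phi|\,dr\,d\sigma
\le\Big(\frac{\log(2r_0/w)}\Theta\Big)^{1/2}\mathcal E^{1/2}.
$$
The mean of $\phi$ over $V$ satisfies the same bound. The surface $X$ is bi-Lipschitz to a closed connected Riemannian surface. By the Poincar\'e inequality, the means of $\phi$ over $V$ and over $X$ differ by at most $C\mathcal E^{1/2}$, where $C$ depends only on $X$. For small $w$, we have
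$$
\Big(\frac{\log(2r_0/w)}\Theta\Big)^{1/2}+C\le\Big(\frac{2\log(1/w)}\Theta\Big)^{1/2},
$$
and the lemma follows.
\end{proof}

\subsection{Maximal Rectangles}
Fix $0<w\le T$, and consider the norm $|(x,y)|_*=\max(|x|/T,|y|/w)$, whose open unit ball is $Q(T,w)$. Define the \textbf{clearance} of a frame $z$ by
$$
\rho(z):=\sup\{r>0\mid Q(rT,rw)\subseteq U_z\}.
$$
It is the radius of the maximal immersed disk at $z$ for this norm, and $E(T,w)=\{\rho\ge1\}$.

\begin{lemma}\label{lem:clearance}
The function $\rho$ is positive and locally Lipschitz on $M$. It satisfies $\rho(z)\le\dist(z,\Sigma)/w$, where the distance is taken from the base point. Almost everywhere,
$$
|\partial_\parallel\rho|\le1/T\qquad\text{and}\qquad|\partial_\perp\rho|\le1/w.
$$
\end{lemma}

\begin{proof}
The set $U_z$ is a neighborhood of $0$, so $\rho(z)>0$. A shortest path to $\Sigma$ gives a vector $v\notin U_z$ with $|v|=\dist(z,\Sigma)$. Then $\rho(z)\le|v|_*\le|v|/w$.

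Let $v\in U_z$. If $|v|_*<\rho(z)$, then Lemma~\ref{lem:immersion}(1) gives $\rho(\tau_vz)\ge\rho(z)-|v|_*$. Otherwise this inequality is trivial. Exchanging $z$ and $\tau_vz$, we obtain
$$
|\rho(\tau_vz)-\rho(z)|\le|v|_*.
$$
Rotating $z$ by an angle $\alpha$ rotates $U_z$ by $-\alpha$. Such a rotation multiplies the norm $|\cdot|_*$ by at most $1+2|\alpha|T/w$, so $\log\rho$ is uniformly Lipschitz on the fibers. These two facts imply the remaining assertions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rectangles}}

\begin{proof}[Proof of Theorem~\ref{thm:rectangles}]
Take $w_0$ from Lemma~\ref{lem:capacity}. For $j\ge0$, put
$$
r_j=\frac{1+2^{-j}}2,\qquad h_j=\mu\{\rho\ge r_j\},\qquad\lambda=\frac A\Theta\cdot\frac{\log(1/w)}{Tw}.
$$
We have to show that $h_0\le256\lambda$.

Fix $j$. Let $\psi$ be equal to $0$ on $[0,r_{j+1}]$, equal to $1$ on $[r_j,\infty)$, and affine in between, with slope $2^{j+2}$. Put $f=\psi\circ\rho$. Since $r_{j+1}>1/2$, Lemma~\ref{lem:clearance} shows that $f$ vanishes over the $(w/2)$-neighborhood of $\Sigma$. In particular $f$ has compact support in $M$. The derivatives of $f$ vanish on the open set $\{\rho<r_{j+1}\}$, so
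$$
\|\partial_\parallel f\|\,\|\partial_\perp f\|\le\frac{4^{j+2}\,h_{j+1}}{Tw}.
$$
The mean of $f_0$ over $X$ is $\int f\,d\mu\ge h_j$. Lemmas~\ref{lem:capacity} and~\ref{lem:energy} give
$$
h_j^2\le\frac{2\log(1/w)}\Theta\cdot2A\cdot\frac{4^{j+2}\,h_{j+1}}{Tw}=64\cdot4^j\lambda\,h_{j+1}.
$$
In terms of $y_j=h_j/(256\cdot4^j\lambda)$, this reads $y_j^2\le y_{j+1}$. Hence $y_0^{2^j}\le y_j\le1/(256\lambda)$ for every $j$, which forces $y_0\le1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

\subsection{All Lengths}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Put $T=R/9$ and $w=2^{10}A\log T/(\Theta T)$. For large $R$ we have $1/T\le w\le\min(w_0,T)$. Theorem~\ref{thm:rectangles} gives $\mu(E(T,w))\le1/4$. By Proposition~\ref{prop:dichotomy},
$$
N(X,R)\ge\frac{\pi A}{32\,w^2}\ge\frac{\pi}{81\cdot2^{25}}\cdot\frac{\Theta^2}A\cdot\frac{R^2}{(\log R)^2}.
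$$
The numerical factor is larger than $10^{-9}$.
\end{proof}

\subsection{Quadratic Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
Put $\kappa=|I|^2/(32\pi A)$. Summation by parts and Proposition~\ref{prop:packing} give
\begin{equation}\label{equ:abel}
G_I(r)=\frac{N_I(r)}r+\int_0^r\frac{N_I(s)}{s^2}\,ds\ \ge\ (2\kappa-o(1))\,r\qquad(r\to\infty).
\end{equation}
We divide by $r^2$ and integrate. By Fubini's theorem,
$$
(2\kappa-o(1))\log R\le\int_0^R\frac{G_I(r)}{r^2}\,dr\le2\int_0^R\frac{N_I(r)}{r^3}\,dr.
$$
Since $N_I$ vanishes on $(0,\ell_0)$, this proves the second inequality in (2). The first one is immediate.

For (3), we claim that for every large $R$ there is $r\in[\ell_0,R)$ with
\begin{equation}\label{equ:burst}
N_I(r)\ge\varepsilon\kappa\,r^{1+\varepsilon}R^{1-\varepsilon}.
\end{equation}
Otherwise the identity in~\eqref{equ:abel} would give $G_I(R-1)\le(1+\varepsilon)\kappa R$, contrary to the inequality in~\eqref{equ:abel}.

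Let $H=\{s\in\R\mid N_I(e^s)\ge\varepsilon\kappa e^{2s}\}$ and $\delta=(1-\varepsilon)/2$. Write $t=\log R$ and $t'=\log r$. The right side of~\eqref{equ:burst} equals $\varepsilon\kappa\exp\big(2t'+2\delta(t-t')\big)$. As $N_I$ is nondecreasing, $H$ contains the interval $[t',t'+\delta(t-t')]$. Consider the continuous function
$$
\Phi(t)=\big|H\cap[\log\ell_0,t]\big|-\delta t.
$$
We have found $t_0$ such that each $t\ge t_0$ admits $t'\in[\log\ell_0,t)$ with $\Phi(t')\le\Phi(t)$. On any interval $[\log\ell_0,t_1]$, the leftmost point where $\Phi$ attains its minimum is therefore less than $t_0$. So $\Phi$ is bounded below, and $H$ has lower density at least $\delta$.
\end{proof}

\subsection{The Logarithm Law}
Given $\varepsilon>0$, we use the following sequences here and in Section~\ref{sec:proofpolygon}:
\begin{equation}\label{equ:sequences}
T_j=2^j,\qquad w_j=j^{2+\varepsilon/3}\,2^{-j},\qquad w'_j=j^{-1-\varepsilon/3}\,2^{-j}.
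\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
If $d_{2T_j}(z)\ge w_j$, then $g_{T_j}z\in E(T_j,w_j)$ by Lemma~\ref{lem:immersion}(3). By Theorem~\ref{thm:rectangles}, this event has probability $O(j^{-1-\varepsilon/3})$. By the Borel--Cantelli lemma, almost every $z$ has $d_{2T_j}(z)<w_j$ for all large $j$.

By Corollary~\ref{cor:nonempty} and the Borel--Cantelli lemma,
\begin{equation}\label{equ:eventuallyempty}
\text{almost every $z$ lies in $E(T_j,w'_j)$ for all large $j$.}
\end{equation}
For such $z$ and $j$, and for $0\le t\le T_j/2$, the set $U_{g_tz}$ contains the open disk of radius $w'_j$ centered at $0$. So $d_{T_j/2}(z)\ge w'_j$. Both bounds extend to all large $T$, because $d_T(z)$ is nonincreasing in $T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:polygon}}\label{sec:proofpolygon}

Part (1) follows from~\eqref{equ:double} and Theorem~\ref{thm:main}(1) and (3).

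\runin{Convention.} In this section $P$ is simply connected, $D$ is its diameter, and $X=X_P$. We regard $\zeta\in\mathcal B$ as a frame of $X$ pointing into one of the two copies of $P$. The two choices differ by the reflection that exchanges the copies. This reflection only changes the sign of the second coordinate in the unfolding, and all conditions below are symmetric under this change.

\subsection{Collisions}
A sufficiently short piece of trajectory can only meet one side or two adjacent sides, and a trajectory in a wedge has a bounded number of reflections. So a trajectory of length $L$ has $O(L+1)$ collisions. Let $L_n(\zeta)$ be the length of the trajectory of $\zeta$ between its first and its $n$-th collision. There is then $\eta=\eta(P)>0$ such that, for all large $n$,
\begin{equation}\label{equ:lengths}
5\eta n\le L_n(\zeta)\le(n-1)D.
\end{equation}

For almost every $z\in M$, let $\zeta(z)\in\mathcal B$ be the first collision of the trajectory of $z$. It occurs at a time $t(z)\in[0,D]$. Writing the Liouville measure in flow-box coordinates over $\mathcal B$ gives
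\begin{equation}\label{equ:pushforward}
\zeta_*\mu=\frac{\ell^-}{\pi A}\,\nu,
\end{equation}
where $\ell^-\in(0,D]$ is the length of the chord that precedes the collision.

\subsection{Cells of Pinched Trajectories}

\begin{definition}
A frame $z$ is \textbf{$(T,w)$-pinched} if $g_tz$ is defined for all $t$, and the four frames
$$
\tau_{(0,\pm w/2)}\,g_{3T/2}\,z,\qquad\tau_{(0,\pm w/2)}\,g_{7T/2}\,z
$$
are defined and lie outside $E(T/2,w/2)$.
\end{definition}

By Theorem~\ref{thm:rectangles} and the invariance of $\mu$, there is $C=C(P)$ such that, for $w\le\min(w_0,T)$,
\begin{equation}\label{equ:pinched}
\mu\{z\mid z\text{ is not $(T,w)$-pinched}\}\le C\,\frac{\log(1/w)}{Tw}.
\end{equation}

\begin{lemma}\label{lem:cell}
Let $T\ge2D$, let $z$ be $(T,w)$-pinched, and let $\zeta=\zeta(z)=(s,\varphi)$. Suppose that $L_n(\zeta)\ge5T$. Then $\nu(C_n(\zeta))\le40w^2/T$, and every $(s',\varphi')\in C_n(\zeta)$ satisfies
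$$
|s'-s|\le\frac{6w}{\cos\varphi},\qquad|\varphi'-\varphi|\le\frac{2w}T.
$$
\end{lemma}

\begin{proof}
Put $L=L_n(\zeta)$, and unfold the trajectory of $\zeta$ to the segment $[0,L]\times\{0\}$. It meets unfolded sides $e_1,\dots,e_n$, and between $e_i$ and $e_{i+1}$ it runs in a copy $P_i$ of $P$. Let $\zeta'\in C_n(\zeta)$. Its trajectory unfolds in the same copies to a segment whose endpoints are within $D$ of $(0,0)$ and $(L,0)$. This segment lies on a line $y=a+bx$ and runs from left to right.

\smallskip
\noindent\underline{The region between the two trajectories.}
We claim that
\begin{equation}\label{equ:between}
(0,a+bx)\in U_{g_x\zeta}\qquad\text{for }D<x<L-D.
\end{equation}
This is a form of the convexity of cells~\cite{Kat87}. For $t\in[0,1]$, let $l_t$ be the line $y=t(a+bx)$. The lines $l_0$ and $l_1$ cross $e_i$ in the same sense. So one endpoint of $e_i$ is strictly above both lines, and the other is strictly below both. The same then holds for $l_t$, which therefore crosses the interior of $e_i$.

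The chords of $l_0$ and $l_1$ from $e_i$ to $e_{i+1}$, together with the parts of $e_i$ and $e_{i+1}$ between them, bound a quadrilateral, a triangle, or two triangles with a common vertex. The boundary of this region lies in $P_i$, which is simply connected. So the interior of the region lies in the interior of $P_i$. In the third case the common vertex does too, since it is on the open chord of $l_0$. Hence the open chord of each $l_t$ lies in the interior of $P_i$.

It follows that the parts of the lines $l_t$ between $e_1$ and $e_n$ unfold a continuous family of billiard trajectories that avoid the vertices. For $D<x<L-D$, their points with abscissa $x$ form a geodesic of $X^*$, which develops to the vertical segment from $(x,0)$ to $(x,a+bx)$. This proves~\eqref{equ:between}.

\smallskip
\noindent\underline{Four vertices near the trajectory.}
Suppose that $(0,w)\in U_{g_xz}$ for every $x\in(T,2T)$. Lemma~\ref{lem:immersion}(3), applied to $(T,2T)\times(0,w)$, would give $\tau_{(0,w/2)}g_{3T/2}z\in E(T/2,w/2)$. This is impossible since $z$ is pinched. The same argument applies to $(0,-w)$ and to the interval $(3T,4T)$. After shifting time by $t(z)$, we find
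$$
x_1^\pm\in(T,2T)-t(z),\qquad x_2^\pm\in(3T,4T)-t(z)
$$
such that $(0,\pm w)\notin U_{g_x\zeta}$ for $x=x_i^\pm$. All four numbers lie in $(D,L-D)$. The sets $U_{g_x\zeta}$ are star-shaped, so~\eqref{equ:between} gives
$$
a+bx_i^+<w\qquad\text{and}\qquad a+bx_i^->-w\qquad(i=1,2).
$$
Since $x_2^+-x_1^->T$ and $x_2^--x_1^+>T$, we get $|b|\le2w/T$. Since $0<x_1^\pm<2T$, we then get $|a|\le5w$.

\smallskip
\noindent\underline{Conclusion.}
The measure $\nu$ is the standard invariant measure on oriented lines, which equals $(1+b^2)^{-3/2}\,da\,db$ in these coordinates. So $\nu(C_n(\zeta))\le10w\cdot4w/T$. Moreover $|\varphi'-\varphi|\le|b|$. Finally, the base point of $\zeta'$ is at distance $|s'-s|\cos\varphi$ from the real axis, and this distance is at most $|a|+|b|D\le6w$.
\end{proof}

\subsection{Complexity and the Size of Cells}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}(2)]
Put $T=\eta n$ and $w=C'\log T/T$, where $C'\ge\max(1,2C)$ is fixed. For large $n$, the pinched frames have measure at least $1/2$ by~\eqref{equ:pinched}. By~\eqref{equ:lengths} and Lemma~\ref{lem:cell}, their first collisions lie in $n$-cells of $\nu$-measure at most $40w^2/T$. By~\eqref{equ:pushforward},
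$$
\frac12\le p(n)\cdot\frac D{\pi A}\cdot\frac{40w^2}T.
$$
Thus $p(n)\ge cn^3/(\log n)^2$ for large $n$. After decreasing $c$, this holds for all $n\ge2$.

For convex $P$, Cassaigne, Hubert and Troubetzkoy~\cite{CHT} proved that $p(n)=\sum_{j=0}^{n-1}N_c(j)$. Here $N_c(j)$ counts the generalized diagonals with at most $j$ links, with the sides excluded and the vertices counted as diagonals with no link. In particular $p(2n)\ge nN_c(n)$. A diagonal of length at most $R$ has $O(R+1)$ links, so part (1) gives $\limsup N_c(n)/n^2>0$. Hence $\limsup p(n)/n^3>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}(3)]
The density in~\eqref{equ:pushforward} is positive. So it is enough to prove the bounds for $\zeta=\zeta(z)=(s,\varphi)$, for $\mu$-almost every $z$. We use the sequences~\eqref{equ:sequences}.

By~\eqref{equ:pinched} and the Borel--Cantelli lemma, almost every $z$ is $(T_j,w_j)$-pinched for all large $j$. Given a large $n$, choose $j$ with $T_j\le\eta n<2T_j$. Lemma~\ref{lem:cell} gives
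$$
\nu\big(C_n(\zeta)\big)\le40\,j^{4+2\varepsilon/3}\,8^{-j},\qquad\diam C_n(\zeta)=O\big(j^{2+\varepsilon/3}\,2^{-j}\big),
$$
where the implied constant depends on $\zeta$. These imply the two upper bounds.

For the lower bounds, let $j$ be the least integer with $T_j\ge(n+1)D+1$. By~\eqref{equ:eventuallyempty}, we may assume that $z\in E(T_j,w'_j)$. For large $n$, the set
$$
V=\Big\{(s',\varphi')\ \Big|\ |s'-s|<\frac{w'_j}2,\quad|\varphi'-\varphi|<\frac{w'_j}{2T_j}\Big\}
$$
is a connected subset of $\mathcal B$. In the coordinates given by $\exp_z$, a point of $V$ starts within $w'_j/2$ of $(t(z),0)$, at an angle less than $w'_j/(2T_j)$ with the real axis. Its trajectory of length $nD$ therefore stays in $Q(T_j,w'_j)$ and meets no vertex. So the first $n$ collisions exist on all of $V$, and the sides on which they occur are locally constant. Hence $V\subseteq C_n(\zeta)$. For large $n$, we obtain
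$$
\nu\big(C_n(\zeta)\big)\ge\frac{\cos\varphi}2\,j^{-2-2\varepsilon/3}\,8^{-j},\qquad\diam C_n(\zeta)\ge j^{-1-\varepsilon/3}\,2^{-j}.
$$
These imply the two lower bounds.
\end{proof}

\begin{thebibliography}{MTW18}

\bibitem[CHT02]{CHT}
J.~Cassaigne, P.~Hubert and S.~Troubetzkoy, \emph{Complexity and growth for polygonal billiards}, Ann. Inst. Fourier \textbf{52} (2002), 835--847.

\bibitem[Doz19]{Doz}
B.~Dozier, \emph{Equidistribution of saddle connections on translation surfaces}, J. Mod. Dyn. \textbf{14} (2019), 87--120.

\bibitem[For97]{For}
G.~Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. (2) \textbf{146} (1997), 295--344.

\bibitem[FM25]{FM}
G.~Forni and N.~Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128.

\bibitem[Fu25]{Fu}
K.~Fu, \emph{Siegel--Veech measures of convex flat cone spheres}, arXiv:2504.14731.

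\bibitem[GKT95]{GKT}
G.~Galperin, T.~Kr\"uger and S.~Troubetzkoy, \emph{Local instability of orbits in polygonal and polyhedral billiards}, Comm. Math. Phys. \textbf{169} (1995), 463--473.

\bibitem[GR09]{GR}
E.~Gutkin and M.~Rams, \emph{Growth rates for geometric complexities and counting functions in polygonal billiards}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1163--1183.

\bibitem[Hoo07]{Hoo}
W.~P.~Hooper, \emph{Lower bounds on growth rates of periodic billiard trajectories in some irrational polygons}, J. Mod. Dyn. \textbf{1} (2007), 649--663.

\bibitem[Kat87]{Kat87}
A.~Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. \textbf{111} (1987), 151--160.

\bibitem[Kat04]{Kat04}
A.~Katok, \emph{Five most resistant problems in dynamics}, lecture notes, 2004.

\bibitem[KNT23]{KNT}
T.~Krueger, A.~Nogueira and S.~Troubetzkoy, \emph{On the complexity of polygonal billiards}, arXiv:2312.04133.

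\bibitem[MTW18]{MTW}
L.~Marchese, R.~Trevi\~no and S.~Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, Comment. Math. Helv. \textbf{93} (2018), 225--289.

\bibitem[Mas88]{Mas88}
H.~Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic Functions and Moduli, Vol.~I, Springer, 1988, 215--228.

\bibitem[Mas90]{Mas90}
H.~Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 151--176.

\bibitem[OAI26]{OAI}
OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Sch12]{Sch12}
D.~Scheglov, \emph{Complexity growth of a typical triangular billiard is weakly exponential}, arXiv:1208.4679.

\bibitem[Sch22]{Sch22}
D.~Scheglov, \emph{Complexity lower bound for typical right triangular billiards}, arXiv:2207.00910.

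\bibitem[Tro98]{Tro}
S.~Troubetzkoy, \emph{Complexity lower bounds for polygonal billiards}, Chaos \textbf{8} (1998), 242--244.

\bibitem[Vee98]{Vee}
W.~A.~Veech, \emph{Siegel measures}, Ann. of Math. (2) \textbf{148} (1998), 895--944.

\end{thebibliography}

\end{document}
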